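\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{Long-time behavior of Kawasaki dynamics with a Kac potential:\\ derivation of the Mullins--Sekerka flow}
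\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the conservative particle system from which Giacomin and Lebowitz derived the nonlocal Cahn--Hilliard equation. This is Kawasaki dynamics on a periodic lattice of side $N$ in dimension $d\ge2$, with a ferromagnetic interaction of range $R$, at any temperature below the mean-field critical one. We prove that, on the time scale $N^3/R$, the boundary between the two phases moves by the Mullins--Sekerka flow for as long as this flow is smooth. The limit is taken jointly in $N$ and $R$, under the conditions $R/N\to0$ and $R\ge N^\theta$ for some $\theta>1/(d+1)$. The initial law is required to have asymptotically minimal relative entropy. The proof goes directly from the particles to the interface. It combines a microscopic Gibbs--Thomson identity, a bound on the stress by the excess of free energy, and a stability estimate for the Mullins--Sekerka flow that needs no regularity of the competing interface.
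\end{abstract}

\section{Introduction}

This paper concerns the late stage of phase separation in the particle system behind the nonlocal Cahn--Hilliard equation
\begin{equation}\label{NCH}
\begin{cases}
\partial_t\varphi=\dv\big((1-\varphi^2)\nabla\mu\big),\\
\eps\mu=\beta\varphi-J_\eps*\varphi+F'(\varphi),
\end{cases}
\qquad\text{in }\T^d\times(0,T).
\end{equation}
Here $\varphi\in[-1,1]$ is the local magnetization and $\mu$ is the chemical potential. The kernel $J_\eps=\eps^{-d}J(\cdot/\eps)\ge0$ has range $\eps$, and its integral $\beta>1$ is the inverse temperature. The potential is logarithmic:
\[
F(s)=\mathcal I(s)-\frac\beta2s^2-F_0,\qquad \mathcal I(s)=\frac{1+s}2\ln(1+s)+\frac{1-s}2\ln(1-s),
\]
with $F_0$ chosen so that $\min F=0$. The zeros of $F$ are the two phases $\pm m_\beta$, where $m_\beta=\tanh(\beta m_\beta)>0$. The associated free energy is
\begin{equation}\label{energy}
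E_\eps(u)=\frac1{4\eps}\iint J_\eps(x-y)|u(x)-u(y)|^2\,dx\,dy+\frac1\eps\int F(u)\,dx .
\end{equation}

The particle system consists of spins $\pm1$ on a lattice with $N^d$ sites. The spins interact over $R=\eps N$ lattice spacings, and neighboring spins are exchanged at rates that satisfy detailed balance. Giacomin and Lebowitz \cite{GL1} proved that, for fixed $\eps$, the empirical magnetization converges to the solution of \eqref{NCH} as $N\to\infty$. In \cite{GL2} they argued by matched asymptotic expansions that, for small $\eps$, the phase boundary $\Sigma_t$ follows the Mullins--Sekerka law
\begin{equation}\label{MS}
\begin{cases}
\Delta\bar\mu=0&\text{in }\T^d\setminus\Sigma_t,\\
\bar\mu=\kappa&\text{on }\Sigma_t,\\
V=b\,(\partial_n\bar\mu_+-\partial_n\bar\mu_-)&\text{on }\Sigma_t,
\end{cases}
\qquad\qquad b=\frac{(1-m_\beta^2)\,\sigma}{4m_\beta^2}.
\end{equation}
In \eqref{MS}, $\Sigma_t$ bounds the region $\Omega_t$ occupied by the phase $+m_\beta$, $n$ is its outer normal, $\kappa=\dv_{\Sigma_t}n$, and $V$ is the normal velocity. The functions $\bar\mu_-$ and $\bar\mu_+$ are the restrictions of $\bar\mu$ to $\Omega_t$ and to its complement, and $\sigma$ is the surface tension.

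For a fixed kernel, the long-time behavior of nonlocal Cahn--Hilliard equations has been studied in detail. Attractors, separation from the values $\pm1$ and convergence to an equilibrium are treated in \cite{GG,GGG,Po}. Our starting point is the work of Lv and Wu \cite{LW}, who obtain attractors and convergence to equilibrium under nonlocal dynamic boundary conditions. These results describe where the dynamics ends. They do not describe how the domains of the two phases coarsen on the way, and they concern the equation rather than the particles.

For non-conservative (Glauber) dynamics with Kac potentials, the passage from spins to a moving interface is understood: the limit is mean curvature flow \cite{DOPT,KS}. The proofs exploit the comparison principle for the mesoscopic equation, which fails in the conservative case. There the Mullins--Sekerka law has long been predicted \cite{Sp,GL2}, but we know of no rigorous derivation from a particle system. Related results are available on the continuum side. For the local Cahn--Hilliard equation, convergence to \eqref{MS} is known for specially constructed data \cite{ABC}, in a varifold sense \cite{Chen}, and under additional hypotheses on the limit \cite{Le}. Orlandi \cite{Or} proved spectral estimates for the linearization of \eqref{NCH}. Weak solutions of \eqref{MS} with a sharp dissipation inequality were constructed in \cite{HS}, and Fischer, Hensel, Laux and Simon \cite{FHLS} proved their weak-strong uniqueness for $d\le3$. In equilibrium, the surface tension of Kac models was derived in \cite{ABCP,AB1,AB2}.

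We derive \eqref{MS} from the particle system in a joint limit, in which $R$ may be any power of $N$ with exponent in $(1/(d+1),1)$ (Theorem \ref{main}). A Gronwall comparison of the particles with \eqref{NCH} loses a factor that is exponential in a power of $1/\eps$, so it would only allow logarithmically small $\eps$. Moreover, when $R\ll N^{2/(d+2)}$, the thermal fluctuations $R^{-d/2}$ of the local magnetization exceed the deviation of order $\eps$ that drives the interface. We therefore do not pass through \eqref{NCH}. We use the entropy and its production, as in \cite{GPV}, together with the gradient flow point of view of \cite{SS,FS}. The proof has three parts.

\begin{itemize}
\item[(1)] \textbf{Stability of the limit flow.} We modify the relative energy of \cite{FHLS} by a corrector. As in that paper, the comparison potential is adapted to the competing interface. There the interface is first shown to be a regular graph, which is not possible here. Our corrector is a minimum of affine functionals indexed by Lipschitz graphs. The minimizing graph approximates the interface, and its time derivative never enters (Lemma \ref{graph} and Proposition \ref{stab}).

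\item[(2)] \textbf{Stress and excess free energy.} We show that the microscopic stress differs from the first variation of area by at most a multiple of the relative energy (Lemma \ref{stress}). No equipartition of energy is needed. We apply the $\Gamma$-convergence theorem of Alberti and Bellettini to perturbed kernels.

\item[(3)] \textbf{The Gibbs--Thomson law for the particles.} An algebraic identity writes the current as the gradient of a microscopic chemical potential plus a quadratic term. We show that the latter is negligible (Lemma \ref{quad}). This gives Fick's law and the Gibbs--Thomson law together (Lemma \ref{current}).
\end{itemize}

\noindent\textbf{Outline of the paper.} Section 2 defines the model and states the result. Sections 3, 4 and 5 carry out parts (1), (2) and (3), and Section 6 completes the proof. The Appendix states three known results that we use.

\section{Main Results}

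\subsection{Notation and preliminaries}

Let $d\ge2$, $\T^d=\R^d/\mathbb Z^d$ and $\T_N=(N^{-1}\mathbb Z/\mathbb Z)^d\subset\T^d$. We write $\av=N^{-d}\sum_{x\in\T_N}$, and we identify a function on $\T_N$ with a step function on $\T^d$. The space $\mathcal X=\{\varphi\in L^\infty(\T^d):|\varphi|\le1\}$ carries the weak-$*$ topology, for which it is compact and metrizable. To $\varphi\in\mathcal X$ we associate
\[
\chi=\frac{\varphi+m_\beta}{2m_\beta}.
\]
For $\chi\in BV(\T^d;\{0,1\})$ we write $D\chi=-\nu|D\chi|$; see \cite{AFP} for sets of finite perimeter. The surface tension is
\begin{equation}\label{sigma}
\sigma=\inf\Big\{\frac14\iint\bar J(r-r')|U(r)-U(r')|^2\,dr\,dr'+\int F(U)\,dr\Big\}>0,
\end{equation}
where $\bar J(r)=\int_{\{z_1=r\}}J$ and $U:\R\to[-m_\beta,m_\beta]$ satisfies $U(\pm\infty)=\pm m_\beta$. Constants $c,C>0$ depend only on the data in (A1)--(A4) below and on the test functions at hand.

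\subsection{Problem setting}

For a configuration $\eta\in\{\pm1\}^{\T_N}$, or more generally for $\eta\in[-1,1]^{\T_N}$, set
\[
h(x)=h^\eta(x)=\av_yJ_\eps(x-y)\eta_y\quad(x\in\T^d),\qquad H(\eta)=-\frac12\sum_{x\in\T_N}\eta_xh(x).
\]
The Gibbs measure is $\pi=Z^{-1}e^{-H}$. Let $\eta^{xy}$ be $\eta$ with the spins at $x$ and $y$ exchanged. Kawasaki dynamics, accelerated by $N^2/\eps=N^3/R$, is the Markov process $\eta(t)$ with generator
\[
\mathcal LU(\eta)=\frac{N^2}\eps\sum_{\{x,y\}}\mathsf c\big(H(\eta^{xy})-H(\eta)\big)\big(U(\eta^{xy})-U(\eta)\big),
\]
where the sum runs over nearest-neighbor pairs. Let $\varphi_N(t)\in\mathcal X$ be the step function of $\eta(t)$. Let $f_t$ be the density of the law of $\eta(t)$ with respect to $\pi$, and put $\Ent(f)=\int f\ln f\,d\pi$. The scale of the surface free energy is
\[
\Lambda=\eps N^d=RN^{d-1}.
\]
We make the following assumptions.
\begin{description}
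\item[(A1)] $J\in C_c^\infty(\R^d)$ is radial, nonnegative and supported in the unit ball, $J(0)>0$, and $\beta=\int J>1$.
\item[(A2)] $\mathsf c$ is positive and continuous, $\mathsf c(0)=1$, and $\mathsf c(z)=e^{-z}\mathsf c(-z)$.
\item[(A3)] $\eps=R/N\to0$ as $N\to\infty$, and $R\ge N^\theta$ for some $\theta>1/(d+1)$.
\item[(A4)] $\Sigma_t=\partial\Omega_t\neq\emptyset$, $t\in[0,T]$, is a smooth family of closed embedded hypersurfaces that solves \eqref{MS}. We write $\bar\chi(t)=1_{\Omega_t}$ and $\bar\varphi=m_\beta(2\bar\chi-1)$.
\item[(A5)] $\varphi_N(0)\to\bar\varphi(0)$ in $\mathcal X$ in probability, and $\limsup_{N}\Lambda^{-1}\Ent(f_0)\le\sigma|\Sigma_0|$.
\end{description}
Assumption (A2) makes $\pi$ reversible, and it covers the Metropolis and heat bath rates. For the local existence of smooth Mullins--Sekerka flows, see \cite{ES}. We will use (A3) mostly in the form
\begin{equation}\label{scales}
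R^{-d}=o(\eps),\qquad N^{-d}=o(\eps^2).
\end{equation}

\subsection{Statement of results}

\begin{theorem}\label{main}
Assume {\rm(A1)--(A5)}. Then, for every $\zeta\in C(\T^d)$ and every $\delta>0$,
\[
\lim_{N\to\infty}\PP\Big(\sup_{0\le t\le T}\Big|\frac1{N^d}\sum_{x\in\T_N}\eta_x(t)\zeta(x)-\int_{\T^d}\bar\varphi(t)\zeta\,dx\Big|>\delta\Big)=0 .
\]
Moreover, $\Lambda^{-1}\Ent(f_t)\to\sigma|\Sigma_t|$ for every $t\in[0,T]$.
\end{theorem}

\begin{remark}\label{product}
The value $\sigma|\Sigma_0|$ in (A5) is the smallest one compatible with the convergence of $\varphi_N(0)$; see Section \ref{reduction}. Assumption (A5) holds for independent spins with means $u_N^0(x)$ whenever $u_N^0\to\bar\varphi(0)$ in $L^1$ and $E_\eps(u^0_N)\to\sigma|\Sigma_0|$; see the end of Section \ref{coarse}. Such means are obtained by placing nearly optimal profiles for \eqref{sigma} across $\Sigma_0$ at scale $\eps$.
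\end{remark}

\begin{remark}
The exponent $1/(d+1)$ marks the point at which the thermal correction $(N/R)^d$ to the mean-field free energy reaches the surface order $\Lambda$. The theorem does not cover shorter ranges, and in particular not a fixed $R$. It also does not cover times after a singularity of \eqref{MS}, or domains with walls such as those in \cite{LW}.
\end{remark}

\section{Stability of the Mullins--Sekerka Flow}

This section is deterministic.

\subsection{Auxiliary fields and the corrector}

Let $s(\cdot,t)$ be the signed distance to $\Sigma_t$, negative in $\Omega_t$, and extend the normal by $n=\nabla s$. Let $\Psi_t(\cdot,0):\Sigma_0\to\Sigma_t$ be the parametrization with velocity $Vn$, and put $\Psi_t(y,r)=\Psi_t(y,0)+rn$. Fix $r_0>0$ such that every $\Psi_t$ embeds $\Sigma_0\times\bar I$, where $I=(-2r_0,2r_0)$. We use $(y,r)$ as coordinates in the resulting tube.

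Choose $\zeta_0\in C_c^\infty(I;[0,1])$ equal to $1$ on $[-r_0,r_0]$. Choose $\varrho\in C_c^\infty((-r_0,r_0);[0,1])$ with $\varrho(r)<1$ for $r\ne0$ and $\varrho(r)=1-\alpha r^2$ near $0$. Define
\[
\xi=\varrho(s)n,\qquad X_0=\zeta_0(s)\,(\partial_t\Psi_t)\circ\Psi_t^{-1},\qquad X_1=\zeta_0(s)n .
\]
In $\{|s|<r_0\}$ we have $\partial_ts+X_0\cdot\nabla s=0$. Since coordinate vector fields commute, we also have $\partial_tn+(X_0\cdot\nabla)n-(n\cdot\nabla)X_0=0$ there. Comparing this with the gradient of the first identity gives the case $X=X_0$ of
\begin{equation}\label{sym}
(\nabla X+\nabla X^{\mathsf T})\,n=0\quad\text{in }\{|s|<r_0\},\qquad X\in\{X_0,X_1\}.
\end{equation}
The case $X=X_1$ follows from $|\nabla s|=1$. The same two identities give $\partial_t\xi+(X_0\cdot\nabla)\xi-(\xi\cdot\nabla)X_0=0$ on $\T^d$, and taking the divergence yields
\begin{equation}\label{transport}
\partial_t\dv\xi=\dv(\xi\dv X_0-X_0\dv\xi).
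\end{equation}

For $\chi\in BV(\T^d;\{0,1\})$, a number $\se\ge|D\chi|(\T^d)$ and a time $t$, put
\[
\cE=\se-\int\chi\dv\xi\ \ge\int(1-\xi\cdot\nu)\,d|D\chi|,\qquad
\mathcal V=\int(\chi-\bar\chi)s\ \ge c\|\chi-\bar\chi\|_{L^1}^2 .
\]
In the tube, $1-\xi\cdot\nu\ge c(s^2+|\nu-n|^2)$. Outside it, $\xi=0$.

Extend $\bar\mu_\pm$ smoothly to $\T^d\times[0,T]$ and let $\phi_\pm=\bar\mu_\pm-\dv\xi$. These functions vanish on $\Sigma_t$. We fix $\alpha$ large, and then $r_1\in(0,r_0)$ small compared with the injectivity radius of $\Sigma_0$, so that
\begin{equation}\label{slope}
\partial_r\phi_\pm\ge1\quad\text{for }|r|\le r_1 .
\end{equation}
Let $\mathcal K$ be the set of Lipschitz functions $g$ on $\Sigma_0$ with $|g|\le r_1$ and $|\nabla g|\le1$. For $g\in\mathcal K$ define, in the tube,
\[
\chi_g=1_{\{r<g(y)\}},\qquad \phi_g=\phi_\pm(y,r)-\zeta_0(r)\,\phi_\pm(y,g(y))\quad\text{for }\pm(r-g(y))\ge0 .
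\]
Outside the tube let $\chi_g=\bar\chi$ and $\phi_g=\bar\mu$. Then $\phi_g$ vanishes on the graph of $g$, and it is Lipschitz in $(x,t)$ uniformly in $g$. The corrector is
\[
\cG=\min_{g\in\mathcal K}\cG_g,\qquad \cG_g=\int(\chi-\chi_g)\phi_g\,dx .
\]
The minimum is attained by the Arzel\`a--Ascoli theorem.

\begin{lemma}\label{graph}
There is $\delta_0>0$ such that, if $\cE\le\delta_0$ and $\mathcal V\le\delta_0$, every minimizer $g$ satisfies
\begin{equation}\label{graph1}
\|g\|_{H^1(\Sigma_0)}^2\le C\cE,\qquad\|\chi-\chi_g\|_{L^1}\le C\cE^{d/(d-1)} .
\end{equation}
Moreover, $|\cG|\le\cE/2$, $\|\chi-\bar\chi\|_{L^1}^2\le C\cE$ and $\int\chi\dv X_1\ge|\Sigma_t|/2$.
\end{lemma}

\begin{proof}
The last three claims follow from \eqref{graph1} after decreasing $\delta_0$.

\emph{Step 1: good slices.} This step is the classical maximal function argument for Lipschitz approximation. The perimeter of $\chi$ in $\{|s|>r_1/2\}$ is at most $C\cE$, and $\|\chi-\bar\chi\|_{L^1}$ is small. The relative isoperimetric inequality in each component of this region gives
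\begin{equation}\label{far}
\|\chi-\bar\chi\|_{L^1(\{|s|>r_1/2\})}\le C\cE .
\end{equation}
Equip $\Sigma_0\times I$ with the product metric, and let $\nu'$ and $|D\chi|'$ be the normal and the perimeter measure in this metric. Since $|\nu'-\partial_r|\le C|\nu-n|$, the measure
\[
\ex(U)=\int_{U\times I}(1-\nu_r')\,d|D\chi|'
\]
on $\Sigma_0$ has mass at most $C\cE$. Let $n^+(y)$ and $n^-(y)$ count the upward and downward jumps of the slice $\chi_y=\chi(y,\cdot)$. Then $\int_Un^+\le\ex(U)$ and $n^-\le n^++1$. Hence $|D\chi|'(U\times I)\le|U|+\ex(U)$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{tangential}
|D_y\chi|(U\times I)^2\le2\ex(U)\big(|U|+\ex(U)\big).
\end{equation}
Let $\varsigma\in(0,1)$, to be fixed in Step 2. Call $y_0\in\Sigma_0$ \emph{good} if
\begin{itemize}
\item $\chi_{y_0}=1_{\{r<g_0\}}$ for some $|g_0|\le r_1$;
\item $y_0$ is a Lebesgue point of $y\mapsto\chi_y\in L^1(I)$;
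\item $\ex(B_\ell(y_0))\le\varsigma^2|B_\ell(y_0)|$ for all geodesic balls $B_\ell(y_0)$.
\end{itemize}
If $n^+(y)=0$ and the first condition fails at $y$, then $\chi_y\ne\bar\chi_y$ on a subset of $\{|r|>r_1/2\}$ of length $r_1/2$. So \eqref{far} and the maximal inequality show that the set $\mathcal B$ of remaining points has measure $|\mathcal B|\le C_\varsigma\cE$. At a good point, \eqref{tangential} and Poincar\'e's inequality for each $r$, summed over dyadic radii, give
\begin{equation}\label{good}
\int_{B_\ell(y_0)}\|\chi_y-\chi_{y_0}\|_{L^1(I)}\,dy\le C\varsigma\,\ell^d,\qquad 0<\ell\le6r_1 .
\end{equation}

\emph{Step 2: $g(y_0)=g_0$ at every good point.} Up to a term independent of $g$, we have $\cG_g=\int_{\Sigma_0}\mathsf f(y,g(y))\,dy$. With $\mathcal J$ the Jacobian of $\Psi_t$,
\[
\partial_g\mathsf f(y,g)=\partial_r\phi_-(y,g)\int_{r<g}(1-\chi_y)\zeta_0\mathcal J\,dr-\partial_r\phi_+(y,g)\int_{r>g}\chi_y\zeta_0\mathcal J\,dr .
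\]
By \eqref{slope}, for $g_0\le g\le r_1$,
\begin{equation}\label{mono}
\partial_g\mathsf f(y,g)\ge c(g-g_0)-C\|\chi_y-\chi_{y_0}\|_{L^1(I)} .
\end{equation}
Suppose that $g(y_0)>g_0$. We work in the component of $\Sigma_0$ that contains $y_0$. Let $\ell\in(0,2r_1]$ be the maximum of $g-g_0$ on the compact set $\{g-g_0\ge\frac12\operatorname{dist}(\cdot,y_0)\}$, attained at $y_1$. Then $\operatorname{dist}(y_0,y_1)\le2\ell$, and $g-g_0\le\ell+\frac12\operatorname{dist}(\cdot,y_1)$ everywhere. Put
\[
\hat g=g_0+\ell/2+\operatorname{dist}(\cdot,y_1),\qquad U=\{g>\hat g\}.
\]
The preceding bound and $|\nabla g|\le1$ give $B_{\ell/4}(y_1)\subset U\subset B_\ell(y_1)\subset B_{3\ell}(y_0)$. For $\tau>0$ the function $g_\tau=\min\{g,\max\{g-\tau,\hat g\}\}$ belongs to $\mathcal K$, and $(g-g_\tau)/\tau\to1_U$ boundedly as $\tau\to0$. By minimality, \eqref{mono} and \eqref{good},
\[
0\ge\int_U\partial_g\mathsf f(y,g(y))\,dy\ge c\,\ell^d-C\varsigma\,\ell^d .
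\]
This is false once $\varsigma$ is fixed small enough. The case $g(y_0)<g_0$ is symmetric.

\emph{Step 3: conclusion.} Let $\hat\chi=\chi-\chi_g$. Its slices vanish for $y\notin\mathcal B$. Hence $\|\hat\chi\|_{L^1}\le C\cE$ by \eqref{far}, and
\[
|D_r\hat\chi|(\Sigma_0\times I)\le\int_{\mathcal B}(n^++n^-+1)\le C\cE .
\]
The measure $D\hat\chi$ is concentrated on the graph of $g$ and the reduced boundary of $\{\chi=1\}$, and it is directed along their normals. Thus $|D\hat\chi|'\le\sqrt2\,|D_r\hat\chi|$ except on the part of the reduced boundary where $\nu_r'<1/\sqrt2$. That part has measure at most $C\ex(\Sigma_0)$. Outside the tube, $|D\hat\chi|=|D\chi|$ has mass at most $\cE$. Therefore $\|\hat\chi\|_{BV}\le C\cE$. Since $|\hat\chi|\in\{0,1\}$, Sobolev's inequality gives the second bound in \eqref{graph1}. The first follows from
\[
c\|g\|_{H^1}^2\le|D\chi_g|(\T^d)-\int\chi_g\dv\xi\le\cE+2|D\hat\chi|(\T^d).\qedhere
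\]
\end{proof}

\subsection{The stability estimate}

\begin{proposition}\label{stab}
Let $\chi\in C([0,T];L^1)$ take values in $BV(\T^d;\{0,1\})$ and solve $\partial_t\chi=b\Delta\mu$ with $\mu\in L^2(0,T;H^1)$. Let $\se(t)\ge|D\chi(t)|(\T^d)$ for a.e.\ $t$. Assume that, for a.e.\ $t$ with $\int\chi\dv X_1\ne0$, a constant can be added to $\mu(t)$ so that
\begin{equation}\label{GT}
\Big|\int\chi\dv(\mu X)-\int\chi\dv(\xi\dv X)\Big|\le C_0\cE,\qquad X\in\{X_0,X_1\}.
\end{equation}
Then the function
\[
\Xi=\int\chi\dv\xi+\min\{\cG,\ \delta_0/2-\mathcal V\}
\]
is absolutely continuous, and $\mathcal M=\se-\Xi$ satisfies, for a.e.\ $t$,
\begin{equation}\label{stab1}
\|\chi-\bar\chi\|_{L^1}^2\le C\mathcal M,\qquad-\Xi'\le b\|\nabla\mu\|_{L^2}^2+C\mathcal M .
\end{equation}
The constant $C$ depends only on $C_0$ and the smooth flow. If $\chi(0)=\bar\chi(0)$, then $\Xi(0)=|\Sigma_0|$.
\end{proposition}

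\begin{proof}
We rescale time so that $b=1$. For $t'<t$ and $g\in\mathcal K$,
\begin{align}
\cG_g(t)-\cG_g(t')&=-\int_{t'}^t\!\int\nabla\mu(\tau)\cdot\nabla\phi_g(t)\,dx\,d\tau+\int(\chi-\chi_g)(t')\big(\phi_g(t)-\phi_g(t')\big)\notag\\
&\quad-\int\big(\chi_g(t)-\chi_g(t')\big)\phi_g(t).\label{incr}
\end{align}
The last term is $O(|t-t'|^2)$ because $\phi_g$ vanishes on the graph. Hence $\cG$ and $\Xi$ are absolutely continuous, with $|\Xi'|\le C(1+\|\nabla\mu\|_{L^2})$.

We have $\mathcal M=\max\{\cE-\cG,\ \cE+\mathcal V-\delta_0/2\}$. If $\cE>\delta_0$ or $\mathcal V>\delta_0$, then $\mathcal M\ge\delta_0/2$. Otherwise Lemma \ref{graph} applies and $\mathcal M\ge\cE/2$. This proves the first inequality in \eqref{stab1}. The lemma with $\cE=0$ gives the value of $\Xi(0)$.

The second inequality follows from the bound on $|\Xi'|$ whenever $\mathcal M$ exceeds a fixed small constant. So we may assume that $\mathcal M(t)$ is small. Then Lemma \ref{graph} applies, and $\cG<\delta_0/2-\mathcal V$ near $t$. We may also assume that $\cG$ and $\Xi$ are differentiable at $t$ and that $t$ is a Lebesgue point of $\nabla\mu$.

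Let $g$ be a minimizer at time $t$, and put $\mu_g=\dv\xi+\phi_g$ and $w=\mu-\mu_g$. Since $\cG(t)-\cG(t')\ge\cG_g(t)-\cG_g(t')$, we obtain from \eqref{incr} and \eqref{graph1} that
\[
\Xi'\ge-\int\nabla\mu\cdot\nabla\mu_g+\int\chi_g\,\partial_t\dv\xi-C\cE .
\]
Equivalently,
\begin{equation}\label{s1}
-\Xi'-\|\nabla\mu\|_{L^2}^2\le-\|\nabla w\|_{L^2}^2-\int\nabla\mu_g\cdot\nabla w-\int\chi_g\,\partial_t\dv\xi+C\cE .
\end{equation}

As $\phi_g$ vanishes on the graph, $\int\chi_g\dv(\phi_gX)=0$. So \eqref{GT} and \eqref{graph1} give
\begin{equation}\label{s2}
\int\chi\dv(wX)=\int\chi_g\dv(\xi\dv X-X\dv\xi)+O(\cE),\qquad X\in\{X_0,X_1\}.
\end{equation}
For $X=X_1$ the field $\xi\dv X-X\dv\xi$ vanishes on $\Sigma_t$, so the right-hand side is $O(\sqrt\cE)$. Since $\int\chi\dv X_1\ge|\Sigma_t|/2$, this controls the mean of $w$, and
\begin{equation}\label{s3}
\|w\|_{H^1}\le C\big(\|\nabla w\|_{L^2}+\sqrt\cE\big).
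\end{equation}

Next, $\nabla\mu_g=\nabla\bar\mu-(\chi_g-\bar\chi)(\nabla\bar\mu_+-\nabla\bar\mu_-)+O(|g|+|\nabla g|)$, with the error supported in the tube. On $\Sigma_t$ we have $\nabla\bar\mu_+-\nabla\bar\mu_-=Vn=X_0$. By \eqref{graph1},
\[
\|\nabla\mu_g-\nabla\bar\mu+(\chi-\bar\chi)X_0\|_{L^2}\le C\sqrt\cE .
\]
By \eqref{MS}, $-\int\nabla\bar\mu\cdot\nabla w=\int_{\Sigma_t}Vw=\int\bar\chi\dv(wX_0)$. Therefore
\[
-\int\nabla\mu_g\cdot\nabla w=\int\chi\dv(wX_0)-\int(\chi-\bar\chi)\,w\dv X_0+O\big(\sqrt\cE\,\|\nabla w\|_{L^2}\big).
\]
The middle term is bounded by
\[
C\|\chi-\chi_g\|_{L^2}\|w\|_{L^2}+C\int_{\Sigma_0}|g|\sup_r|w|\,dy\le C\sqrt\cE\,\|w\|_{H^1}.
\]
By \eqref{s2} and \eqref{transport}, the first term equals $\int\chi_g\,\partial_t\dv\xi+O(\cE)$. We insert these facts into \eqref{s1} and use \eqref{s3} and Young's inequality. The right-hand side of \eqref{s1} is then at most $C\cE\le2C\mathcal M$.
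\end{proof}

\section{Free Energy and Stress}

\subsection{Coarse-graining}\label{coarse}

Call a function $\phi$ on $\T^d$ \emph{$\eps$-smooth} if $\|\nabla^j\phi\|_\infty\le C_j\eps^{-j}$ for all $j\ge0$. Examples are $\eps^dJ_\eps$, $h$ and $\eps\nabla h$. The Fourier coefficients of such a function satisfy $|\hat\phi(k)|\le C_j(\eps|k|)^{-j}$. In particular, $\av\phi-\int\phi$ is smaller than any power of $1/N$. We use this without further comment.

Since $J\ge c$ near the origin, the triangle inequality gives
\begin{equation}\label{chain}
\int|u(x+\eps z)-u(x)|^2\,dx\le C\eps E_\eps(u),\qquad|z|\le3 .
\end{equation}
For $u\in[-1,1]^{\T_N}$ let $E^N(u)$ be \eqref{energy} with the integrals replaced by $\av$. By \eqref{chain}, $E^N(u)=(1+O(1/R))E_\eps(u)$. Expanding the square gives
\begin{equation}\label{HI}
H(u)+\sum_x\mathcal I(u_x)=\Lambda E^N(u)+N^dF_0+O(N^{d-3}).
\end{equation}
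The next lemma uses the covering argument familiar from mean-field large deviations; compare \cite{CD}.

\begin{lemma}\label{cg}
There is a map $\eta\mapsto u=u^\eta\in[-1,1]^{\T_N}$ such that, for every $\eps$-smooth $\phi$,
\begin{equation}\label{cg1}
|\av(\eta-u)\phi|\le CN^{-d-3},\qquad|h^\eta-h^u|+\eps|\nabla h^\eta-\nabla h^u|\le CN^{-3},
\end{equation}
and such that $\se_N(\eta):=E^N(u^\eta)$ satisfies
\begin{equation}\label{cg2}
\int e^{\Lambda\se_N}\,d\pi\le e^{o(\Lambda)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $k_N=N^{\theta'}/\eps$ with $\theta'>0$ small. By (A3), $k_N\le N$ and $k_N^d\ln N=o(\Lambda)$. Partition $\mathbb C$ into squares of side $N^{-2d-3}$. Put two configurations in the same cell if, for every $|k|\le k_N$, their coefficients $\av\eta_xe^{2\pi ik\cdot x}$ lie in the same square. There are $e^{o(\Lambda)}$ cells. Let $u^\eta$ be the barycenter of the cell of $\eta$.

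Expanding $\phi$ in a Fourier series gives the first bound in \eqref{cg1}, and the second is a consequence. In particular, $H(\eta)=H(u)+O(N^{d-3})$. By subadditivity of entropy, the cell with barycenter $u$ has at most $2^{N^d}\exp(-\sum_x\mathcal I(u_x))$ elements. With \eqref{HI} we get
\[
\sum_\eta e^{\Lambda\se_N-H}\le2^{N^d}e^{-N^dF_0+o(\Lambda)} .
\]
For independent spins with means $u_x$, the expectation of $H$ is $H(u)+O(N^dR^{-d})=H(u)+o(\Lambda)$. Jensen's inequality with $u\equiv m_\beta$ therefore gives $Z\ge2^{N^d}e^{-N^dF_0-o(\Lambda)}$. This proves \eqref{cg2}.
\end{proof}

The proof also shows that $\ln Z=N^d(\ln2-F_0)+o(\Lambda)$. By \eqref{HI}, independent spins with means $u^0_N$ thus have relative entropy $\Lambda E^N(u_N^0)+o(\Lambda)$. This justifies Remark \ref{product}.

Let $E_*=\sigma|\Sigma_0|+2$, and call $\eta$ \emph{regular} if $\se_N(\eta)\le E_*$. Let $\mathcal X_*$ be the set of $\varphi\in BV(\T^d;\{\pm m_\beta\})$ with $\sigma|D\chi|(\T^d)\le E_*$. It is compact in $L^1$. By Lemma \ref{AB} and \eqref{cg1}, every sequence of regular configurations with $N\to\infty$ has a subsequence along which
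\begin{equation}\label{compact}
\varphi_N\to\varphi\in\mathcal X_*\text{ in }\mathcal X,\qquad u\to\varphi,\ \ h\to\beta\varphi\ \text{ in }L^2,\qquad\liminf\se_N\ge\sigma|D\chi|(\T^d).
\end{equation}

\subsection{The stress estimate}

For a smooth vector field $X$, the microscopic stress is
\[
\cT_N(X)=-\frac1\eps\av\big(\eta\,X\cdot\nabla h+\dv X\,\ln\cosh h\big).
\]
We write $\chi_N=(\varphi_N+m_\beta)/(2m_\beta)$.

\begin{lemma}\label{stress}
Uniformly in $t\in[0,T]$ and in regular configurations, for $X\in\{X_0(t),X_1(t)\}$,
\[
\Big|\cT_N(X)-\sigma\int\chi_N\dv(\xi\dv X)\Big|\le C\Big(\se_N-\sigma\int\chi_N\dv\xi\Big)+o(1).
\]
\end{lemma}

\begin{proof}
It suffices to consider a convergent sequence of times and a sequence of configurations as in \eqref{compact}. For even $k\in C_c(\R^d)$ supported in the unit ball, let
\[
Q_\eps[k](x)=\frac1{4\eps}\int k(z)|u(x+\eps z)-u(x)|^2\,dz .
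\]
These functions are bounded in $L^1$ by \eqref{chain}. After passing to a subsequence, they converge to measures $Q[k]$ for all such $k$, and $Q_\eps[J]+F(u)/\eps$ converges to a measure $\mathfrak e$ of mass $\lim\se_N$. By Lemma \ref{AB}, $\mathfrak e\ge\sigma|D\chi|$. We must bound the limit of the left-hand side by $C\cE_\infty$, where
\[
\cE_\infty=(\mathfrak e-\sigma|D\chi|)(\T^d)+\sigma\int(1-\xi\cdot\nu)\,d|D\chi| .
\]

\emph{Step 1: rewriting the stress.} By \eqref{cg1} we may replace $\eta$ by $u$ and $h$ by $h^u$. Symmetrize in $x$ and $y$, and use $2u_xu_y=u_x^2+u_y^2-(u_x-u_y)^2$. This gives
\[
-\av uX\cdot\nabla h=\frac14\av_{x,y}(u_x-u_y)^2\big(X(x)-X(y)\big)\cdot\nabla J_\eps(x-y)+\frac\beta2\av u^2\dv X+O(\eps^2).
\]
Let $\mathcal N=\mathcal I(u)+\ln\cosh h-uh$. Since $\ln\cosh$ is the Legendre transform of $\mathcal I$ and $\mathcal I''\ge1$, we have $\mathcal N\ge\frac12(u-\tanh h)^2$. Moreover,
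\begin{gather*}
\frac\beta2u^2-\ln\cosh h=F(u)+F_0+u(\beta u-h)-\mathcal N,\\
\av u(\beta u-h)\dv X=\frac12\av_{x,y}J_\eps(x-y)(u_x-u_y)^2\dv X(x)+O(\eps^2).
\end{gather*}
Define $K\in C_c^\infty(\R^d)$ by $\nabla K=-zJ$, so that $\partial_i\partial_jK=-\delta_{ij}J-z_j\partial_iJ$. Let $S_{ij}=Q[\partial_i\partial_jK]$. By Taylor's formula and \eqref{chain},
\begin{equation}\label{T1}
\cT_N(X)=\int\dv X\,d\mathfrak e-\int\nabla X:dS-\frac1\eps\av\mathcal N\dv X+o(1).
\end{equation}
The first term is $\sigma\int\chi\dv(\xi\dv X)+O(\cE_\infty)$, because $\mathfrak e-\sigma\,\xi\cdot\nu|D\chi|$ is a nonnegative measure of mass $\cE_\infty$.

\emph{Step 2: the term with $\mathcal N$.} Let $\tau=1/(2\beta)$ and $u'=u+\tau(\tanh h-u)$. By \eqref{HI} and the convexity of $\mathcal I$,
\begin{align*}
\eps\big(E^N(u')-E^N(u)\big)&\le-\tau\av\mathcal N+\frac{\beta\tau^2}2\av(u-\tanh h)^2+O(N^{-3})\\
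&\le-\frac\tau2\av\mathcal N+O(N^{-3}).
\end{align*}
Since $u'\to\varphi$, Lemma \ref{AB} gives $\liminf E^N(u')\ge\sigma|D\chi|(\T^d)$. Hence $\limsup\eps^{-1}\av\mathcal N\le4\beta\cE_\infty$.

\emph{Step 3: the term with $S$.} First we claim that $Q[k]\le0$ if $\int k=0$ and $\hat k\ge0$. Indeed, for smooth $\zeta$ and $k_\eps=\eps^{-d}k(\cdot/\eps)$, symmetrization gives
\begin{align*}
\int\zeta^2Q_\eps[k]&=\frac1{4\eps}\iint k_\eps(x-y)\zeta(x)\zeta(y)|u(x)-u(y)|^2+O(\eps)\\
&=\frac1{2\eps}\int\zeta u^2\,k_\eps*\zeta-\frac1{2\eps}\int\zeta u\,k_\eps*(\zeta u)+O(\eps)\le C\eps,
\end{align*}
since $k_\eps*\zeta=O(\eps^2)$.

Next choose an even $\omega\in C_c^2(\R^d)$ with $|\nabla^2\omega|\le J/2$ and $\hat\omega(z)\ge c(1+|z|^2)^{-d-2}$. A small multiple of the Bessel kernel of order $2d+4$, multiplied by a positive definite cutoff with small support, has these properties. Then $|\hat K|\le C\hat\omega$. For a unit vector $\bv$, the claim applied to $k=-C\partial_\bv^2\omega\pm\partial_\bv^2K$ gives
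\[
|\bv\cdot S\bv|\le CQ[\partial_\bv^2\omega].
\]
The kernel $J-\partial_\bv^2\omega$ is even and at least $J/2$. For a unit vector $\nu$, its integral over the hyperplane $\{z\cdot\nu=r\}$ equals
\[
\bar J(r)-(\bv\cdot\nu)^2\int_{\{z\cdot\nu=r\}}\partial_\nu^2\omega\ \ge\ \Big(1-\frac12(\bv\cdot\nu)^2\Big)\bar J(r).
\]
Lemma \ref{AB} for this kernel yields $\mathfrak e-Q[\partial_\bv^2\omega]\ge\sigma(1-\frac12(\bv\cdot\nu)^2)|D\chi|$. Therefore
\begin{equation}\label{T2}
|\bv\cdot S\bv|\le C\big(\mathfrak e-\sigma|D\chi|+(\bv\cdot\nu)^2|D\chi|\big).
\end{equation}
Using a countable dense set of directions, we see that \eqref{T2} holds for the densities with respect to $\mathfrak e$ at almost every point, for all $\bv$ simultaneously.

Now diagonalize the symmetric part of $\nabla X$ at each point. If $|s|<r_0$, every eigenvector $\bv$ with a nonzero eigenvalue is orthogonal to $n$ by \eqref{sym}, so $(\bv\cdot\nu)^2\le|\nu-n|^2\le C(1-\xi\cdot\nu)$. If $|s|\ge r_0$, then $1-\xi\cdot\nu=1$. Thus $|\int\nabla X:dS|\le C\cE_\infty$, which completes the estimate of \eqref{T1}.
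\end{proof}

\section{Local Equilibrium and the Current}

\subsection{Entropy bounds}\label{reduction}

By \eqref{cg2}, the event $\ln f_0\le\Lambda(\se_N-\delta)$ has vanishing probability at time $0$, for every $\delta>0$. By \eqref{compact} and (A5), so does the event $\se_N\le\sigma|\Sigma_0|-\delta$. The negative part of $\ln f_0$ has expectation at most $1$. The entropy bound in (A5) therefore forces
\begin{equation}\label{L1conv}
\Lambda^{-1}\ln f_0(\eta(0))\to\sigma|\Sigma_0|\quad\text{in }L^1(\PP).
\end{equation}
We condition the initial law on an event of probability $1-o(1)$. Until the last step of Section 6 we may then assume that
\[
f_0\le e^{\Lambda(\sigma|\Sigma_0|+o(1))},\qquad|\av\eta|\le m_\beta\ \text{ almost surely}.
\]
Both bounds persist in time. By \eqref{cg2},
\begin{equation}\label{tail}
\PP\big(\eta(t)\text{ is not regular}\big)\le e^{-\Lambda}\le e^{-N}.
\end{equation}
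All our observables are bounded by a power of $N$, so irregular configurations never contribute. Suprema over configurations will refer to those with $|\av\eta|\le(1+m_\beta)/2$.

For arbitrary sites $x,z$ put
\[
c_{xz}=e^{-(H(\eta^{xz})-H(\eta))/2},\qquad W_{xz}=(\eta_x-\eta_z)c_{xz},\qquad\cD_{xz}=\int c_{xz}\big(\sqrt{f_t(\eta^{xz})}-\sqrt{f_t(\eta)}\big)^2d\pi .
\]
The $c_{xz}$ are bounded above and below. For a direction $i$ we always write $\be=e_i/N$ and $y=x+\be$. By (A2), the jump rate across $\{x,y\}$ is $\psi_{xy}c_{xy}$, where $\psi_{xy}$ is invariant under the exchange of $x$ and $y$. Both $\psi_{xy}$ and $c_{xy}$ tend to $1$ uniformly. Define the rescaled current and dissipation by
\[
j_{x,i}=\frac N\eps W_{xy},\qquad\cD_N(t)=\frac{2N^2}{\eps^2}\sum_i\av_x\cD_{xy} .
\]
The inequality $(a-a')(\ln a-\ln a')\ge4(\sqrt a-\sqrt{a'})^2$ gives $\frac d{dt}\Ent(f_t)\le-(1-o(1))\Lambda\cD_N$. By \eqref{cg2} and the entropy inequality, $\Lambda\E\se_N(t)\le\Ent(f_t)+o(\Lambda)$. Hence, uniformly in $t$,
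\begin{equation}\label{EDI}
\E\se_N(t)+\int_0^t\cD_N-o(1)\le\frac{\Ent(f_t)}\Lambda+\int_0^t\cD_N\le\sigma|\Sigma_0|+o(1).
\end{equation}
For a family $A=(A_x(\eta,t))$ we write
\[
\langle A\rangle=\int_0^T\E\av_xA_x(\eta(t),t)\,dt,\qquad\|A\|=\langle|A|^2\rangle^{1/2}.
\]

\begin{lemma}\label{exchange}
For every function $A(\eta)$, all sites $x,z$ and all lattice vectors $\mathbf u$,
\begin{gather}
|\E AW_{xz}|\le\cD_{xz}^{1/2}\big(\E A^2(\eta_x-\eta_z)^2c_{xz}\big)^{1/2}+C\sup_\eta|A(\eta^{xz})-A(\eta)|,\label{ex1}\\
\av_x\cD_{x,x+\mathbf u}\le C|\mathbf u|^2\eps^2\cD_N .\label{ex2}
\end{gather}
\end{lemma}

\begin{proof}
Let primes denote evaluation at $\eta^{xz}$, and write $f=f_t$. Since $W_{xz}\pi$ is odd under the exchange,
\[
\int fAW_{xz}\,d\pi=\int(\sqrt f-\sqrt{f'})\sqrt f\,AW_{xz}\,d\pi+\frac12\int\sqrt{ff'}\,(A-A')W_{xz}\,d\pi .
\]
This gives \eqref{ex1}.

For \eqref{ex2}, join $x$ to $x+\mathbf u$ by a shortest lattice path and mark every $\lceil R\rceil$-th vertex, as well as the endpoints. The total interaction among the marked vertices is at most $CR^{-d}/\eps\le C$. The total interaction among the vertices between two consecutive marks is at most $CR^{2-d}\le C$. Conditionally on all other spins, the law under $\pi$ of either family is thus comparable to a product measure with means bounded away from $\pm1$. We apply Lemma \ref{moving} to the marked vertices and then to each segment. This gives $\cD_{x,x+\mathbf u}\le CN|\mathbf u|\sum\cD_{x'y'}$, where the sum runs over the bonds of the path. Averaging over translations proves \eqref{ex2}.
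\end{proof}

Call a bounded field $A=(A_{x,i})$ \emph{almost invariant} if the exchange of $x$ and $y$ changes $A_{x,i}$ by $o(\eps/N)$, uniformly. For such fields \eqref{ex1} gives, at each time,
\begin{equation}\label{flux}
|\E\av A\cdot j|\le\cD_N^{1/2}\Big(\E\av\sum_iA_{x,i}^2(1-\eta_x\eta_y)c_{xy}\Big)^{1/2}+o(1).
\end{equation}
In particular, $|\langle A\cdot j\rangle|\le C\|A\|+o(1)$.

\subsection{The microscopic chemical potential}

Define $\lambda=\lambda(\eta)$ by
\[
e^{2\lambda}=\frac{\av1_{\{\eta_x=1\}}e^{-h(x)}}{\av1_{\{\eta_x=-1\}}e^{h(x)}},
\]
and set
\begin{gather*}
v=h+\lambda,\qquad\sm=\tanh v,\qquad\rho_x=R(v_y-v_x),\\
p_x=e^{-\eta_xv_x},\qquad q_x=\eta_xp_x,\qquad a_x=q_x\cosh v_x .
\end{gather*}
All these quantities are bounded, and $p\ge c$. The choice of $\lambda$ means that $\av q=0$. The following identities are elementary:
\begin{equation}\label{alg}
\eta_x=\sm_x+q_x\sech v_x,\qquad p_x=\sech v_x-\sm_xq_x,\qquad W_{xz}=\gamma_{xz}(q_xp_z-p_xq_z).
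\end{equation}
Here $\gamma_{xz}=\exp\big(2N^{-d}(J_\eps(0)-J_\eps(x-z))\big)=1+O(R^{-d})$ does not depend on $\eta$. Combining the last two identities gives the key formula
\begin{equation}\label{key}
\gamma_{xy}^{-1}\cosh v_x\cosh v_y\,W_{xy}=a_x-a_y-a_xa_y(\sm_y-\sm_x).
\end{equation}
Thus $a$ plays the role of $\eps$ times the chemical potential, up to the constant $\lambda$.

Consider regular configurations. By \eqref{cg1} and \eqref{chain}, $\av\rho^2\le C\eps$. By \eqref{cg1} and \eqref{compact},
\[
\av\eta e^{-\eta h}=\av(u\cosh h-\sinh h)+o(1)\to0 .
\]
Hence $\lambda\to0$ uniformly, and $\sm\to\varphi$ in $L^2$ along the sequences in \eqref{compact}.

For a function $U(\eta)$, let $\partial_zU$ be half the difference of its values for $\eta_z=1$ and $\eta_z=-1$. Then $U-\eta_z\partial_zU$ does not depend on $\eta_z$. We use three classes of functions, which may depend on $N$ and $t$ with uniform bounds.
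\begin{itemize}
\item $\Phi(\eta)$ is \emph{slow} if it is bounded, $|\partial_z\Phi|\le CN^{-d}$ for all $z$, and a nearest-neighbor exchange changes it by at most $CN^{-d}/R$. For example, $\lambda$ is slow. By \eqref{scales}, fields with slow entries are almost invariant.
\item $G_x$ is \emph{local} if it is a slow function times a smooth function of $x$ and of the values $v_{x+k\be}$, $\rho_{x+k\be}$, $|k|\le d$.
\item $A_x$ is \emph{admissible} if it is bounded, $\sum_z\|\partial_zA_x\|_\infty\le C$ and $\|\partial_xA_x\|_\infty\le CR^{-d}$.
\end{itemize}
Local families are admissible, and so are $\eta_z$, $p_z$, $q_z$ for a neighbor $z$ of $x$. Products of admissible families are admissible. For local $G$, Taylor's formula and \eqref{scales} give\begin{equation}\label{self}
\partial_xG_x=R^{-d}G'_x+o(\eps^2)\quad\text{with $G'$ local}.
\end{equation}

By \eqref{scales} we can choose a length $l$ with
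\[
\eps\le l=o(\sqrt\eps),\qquad(Nl)^{-d}=o(\eps^2).
\]
Let $\bar p_x$ and $\bar q_x$ be the averages of $p$ and $q$ over the lattice points of the ball $B_l(x)$. Define
\[
\vartheta_x=\bar q_x/\bar p_x,\qquad\mu_N=\vartheta/\eps .
\]
A spin flip changes $\bar p_x$ and $\vartheta_x$ by at most $C(Nl)^{-d}$, and $\vartheta_x$, $\vartheta_y$ are admissible.

\begin{lemma}\label{replace}
We have $\|\mu_N\|\le C$ and $\langle|\rho_x|(\vartheta_x^2+\vartheta_y^2)\rangle=o(\eps^2)$. For admissible $A$,
\begin{equation}\label{rep}
\langle Aq\rangle=\langle Ap\,\vartheta\rangle+\langle p_x\,\partial_xA_x\rangle+o(\eps^{3/2})\|A\|+o(\eps^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $x'=x+\mathbf u$. By \eqref{alg}, $(\vartheta_x-\vartheta_{x'})^2$ is the average over $z\in B_l(x)$ and $z'\in B_l(x')$ of
\[
\frac{\vartheta_x-\vartheta_{x'}}{\bar p_x\bar p_{x'}\gamma_{zz'}}\,W_{zz'} .
\]
Lemma \ref{exchange} gives
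\[
\|\vartheta-\vartheta_{\cdot+\mathbf u}\|^2\le C(|\mathbf u|+l)\,\eps\,\|\vartheta-\vartheta_{\cdot+\mathbf u}\|+C(Nl)^{-d}.
\]
Hence $\|\mu_N-\mu_N(\cdot+\mathbf u)\|\le C|\mathbf u|+o(1)$, uniformly in $\mathbf u$. The same argument, with $B_l(x')$ replaced by the whole torus where $\av q=0$, gives $\|\mu_N\|\le C$.

Let $\mu_N^\delta$ be the average of $\mu_N$ over balls of radius $\delta$. Then $\|\mu_N-\mu_N^\delta\|\le C\delta+o(1)$ and $\sup_x|\mu_N^\delta|^2\le C\delta^{-d}\av\mu_N^2$. Since $\av|\rho|\le C\sqrt\eps$ on regular configurations,
\[
\langle|\rho|\mu_N^2\rangle\le C\delta^2+C\delta^{-d}\sqrt\eps+o(1).
\]
The same holds with $\mu_N$ evaluated at $y$. Letting $N\to\infty$ and then $\delta\to0$ proves the second claim.

For \eqref{rep}, let $A^0_x=A_x-\eta_x\partial_xA_x$. By \eqref{alg}, $A^0_x(q_x-p_x\vartheta_x)$ is the average over $z\in B_l(x)$ of $A_x^0W_{xz}/(\bar p_x\gamma_{xz})$. The exchange of $x$ and $z$ changes $A_x^0/\bar p_x$ by at most $C\|\partial_zA_x\|_\infty+C(Nl)^{-d}$. The average of this bound over $z$ is $O((Nl)^{-d})$. Lemma \ref{exchange} therefore gives
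\[
|\langle A^0(q-p\vartheta)\rangle|\le Cl\eps(\|A\|+R^{-d})+C(Nl)^{-d}.
\]
The remaining part of $\langle A(q-p\vartheta)\rangle$ is $\langle(p_x-q_x\vartheta_x)\partial_xA_x\rangle=\langle p_x\partial_xA_x\rangle+O(\eps R^{-d})$.
\end{proof}

For admissible $A$ we deduce that
\begin{equation}\label{one}
\langle Aq\rangle=O(\eps),\qquad\eps^{-1}\langle Aa\rangle=\langle A\mu_N\rangle+o(1).
\end{equation}
For the second claim, apply \eqref{rep} to $A\cosh v$ and use $p\cosh v=1-q\sinh v$. The resulting term $\langle A\vartheta\,q\sinh v\rangle$ is $o(\eps)$, by another application of \eqref{rep}. Of course, \eqref{rep} and \eqref{one} can also be applied at the site $y$.

\begin{lemma}\label{quad}
Let $G$ be local and $|k|\le d$. Then
\begin{gather}
\langle G_x\,\rho_{x+k\be}\,\varpi\rangle=O(\eps)\quad\text{for }\varpi\in\{1,\eta_x,\eta_y,\eta_x\eta_y\},\label{total}\\
\langle G_x\,\rho_x\,q_xq_y\rangle=o(\eps^2).\label{two}
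\end{gather}
\end{lemma}

\begin{proof}
By \eqref{alg} and \eqref{one}, we may replace the spins in $\varpi$ by $\sm$ at a cost $O(\eps)$. So it suffices to prove \eqref{total} for $\varpi=1$. In $G$, set every $\rho$ equal to $0$ and every $v$ equal to $v_{x+k\be}$. This changes $G_x\rho_{x+k\be}$ by at most $C\sum_{|k'|\le d}\rho^2_{x+k'\be}$, which contributes $O(\eps)$. Up to an error of the same kind, what is left has the form
\[
\Phi\,R\,\big[\hat G(x,v_{x+(k+1)\be})-\hat G(x,v_{x+k\be})\big]
\]
with $\Phi$ slow and $\hat G$ smooth. After summation by parts its average is $O(R/N)=O(\eps)$.

For \eqref{two}, apply \eqref{rep} to $A=G\rho\,q_y$, for which $\|A\|\le C\sqrt\eps$:
\[
\langle G\rho\,q_xq_y\rangle=\langle G\rho\,p_x\vartheta_x\,q_y\rangle+\langle p_x\,\partial_x(G\rho\,q_y)\rangle+o(\eps^2).
\]
To the first term apply \eqref{rep} at $y$. Since $|\partial_y(G\rho\,p_x\vartheta_x)|\le CR^{-d}|\vartheta_x|+C(Nl)^{-d}$, this term equals $\langle G\rho\,p_xp_y\vartheta_x\vartheta_y\rangle+o(\eps^2)$. It is $o(\eps^2)$ by Lemma \ref{replace}.

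For the second term, use \eqref{self} and the fact that the derivative of $q_y$ with respect to $v_y$ is $-p_y$. We get
\[
\partial_x(G\rho\,q_y)=R^{-d}\big(G''q_y-J(e_i/R)\,G\rho\,p_y\big)+o(\eps^2)
\]
with $G''$ local. Now $\langle p_xG''q_y\rangle=O(\eps)$ by \eqref{one}, and $\langle G\rho\,p_xp_y\rangle=O(\eps)$ by \eqref{total}. Finally, $R^{-d}\eps=o(\eps^2)$.
\end{proof}

\begin{lemma}\label{current}
Let $\Phi$ be slow, let $X(x,t)$ be a smooth vector field, and let $Y=X$ or $Y=\sm X$. There is an almost invariant field $A$ with $A_{x,i}=\Phi\,Y_i(x)\cosh^2v_x+O(1/R)$ and
\[
\langle A\cdot j\rangle=\eps^{-1}\langle\Phi\,a\dv Y\rangle+o(1).
\]
\end{lemma}

\begin{proof}
Fix a direction $i$. The central difference formula of order $2d$ provides numbers $\alpha_k=\alpha_{1-k}$, $1-d\le k\le d$, with sum $1$, such that $\bar Y_x=\sum_k\alpha_kY_i(x+k\be)$ satisfies
\[
N(\bar Y_x-\bar Y_{x-\be})=\partial_iY_i(x)+O(R^{-2d}/\eps).
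\]
Here we used that $Y$ is $\eps$-smooth. Let $\tilde A_x=\gamma_{xy}^{-1}\Phi\,\bar Y_x\cosh v_x\cosh v_y$. Multiply \eqref{key} by $N\eps^{-1}\Phi\bar Y_x$ and sum by parts. Since $N/(\eps R)=\eps^{-2}$, we obtain
\[
\langle\tilde A\,j_{\cdot,i}\rangle=\eps^{-1}\langle\Phi\,a\,\partial_iY_i\rangle+O(R^{-2d}\eps^{-2})-\eps^{-2}\langle G\rho\,q_xq_y\rangle
\]
with $G$ local. The last two terms tend to $0$ by \eqref{scales} and \eqref{two}.

Let $A_{x,i}=\frac12(\tilde A_x(\eta)+\tilde A_x(\eta^{xy}))$, which is exactly invariant. It remains to show that $\langle(A_{\cdot,i}-\tilde A)j_{\cdot,i}\rangle\to0$. If $\eta_x\ne\eta_y$, the exchange changes $v_{x+k\be}$ by $\eta_x\kappa_k+O(N^{-d}/R)$, where
\[
\kappa_k=2R^{-d}\big(J((k-1)e_i/R)-J(ke_i/R)\big)=-\kappa_{1-k}=O(R^{-d-2}).
\]
As a function of the values $v_{x+k\be}$ and $X(x+k\be)$, the weight $\tilde A_x$ is symmetric under $k\mapsto1-k$. The term linear in the $\kappa_k$ therefore vanishes when these values do not depend on $k$. Taylor's formula gives, for $\eta_x\ne\eta_y$,
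\[
A_{x,i}-\tilde A_x=\eta_xR^{-d-3}\sum_{|k|\le d}G^k_x\,\rho_{x+k\be}+O\big(R^{-d-2}/N+R^{-2d-4}+N^{-d}/R\big)
\]
with local $G^k$. Also $\eta_xW_{xy}=\gamma_{xy}(1-\eta_x\eta_y)p_xp_y$. By \eqref{total} and $N/\eps=R\eps^{-2}$,
\[
|\langle(A_{\cdot,i}-\tilde A)j_{\cdot,i}\rangle|\le C\big(R^{-d-2}\eps^{-1}+R^{-2d-3}\eps^{-2}+N^{-d}\eps^{-2}\big)\to0 .\qedhere
\]
\end{proof}

\section{Convergence to the Mullins--Sekerka Flow}

\noindent\textbf{Proof of Theorem \ref{main}.} We pass to subsequences freely, since the limit will be identified. Put $M=1-m_\beta^2$. A \emph{cylinder function} $\Phi(t,\varphi)$ is a smooth function of $t$ and of finitely many integrals $\int\varphi\,\zeta_k(\cdot,t)$ with smooth $\zeta_k$. Evaluated at $\varphi_N$, it is slow. A \emph{cylinder field} is a finite sum of products $\Phi(t,\varphi)X(x,t)$ with smooth $X$.

\medskip
\emph{Step 1: limit objects.} Let $\Phi$ be a cylinder function, with functional derivative $\Phi'$. Taylor's formula gives
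\begin{equation}\label{gen}
\mathcal L\Phi=\av\sum_i\psi_{xy}\big(\partial_i\Phi'(x)+O(1/N)\big)j_{x,i}+O(1/\Lambda),
\end{equation}
and the field multiplying $j$ is almost invariant. By \eqref{flux} and \eqref{EDI}, the functions $t\mapsto\E\Phi(t,\varphi_N(t))$ are equicontinuous. So the law of $\varphi_N(t)$ converges, for every $t$, to a law $P_t$ that is weakly continuous in $t$. We have $P_0=\delta_{\bar\varphi(0)}$, and $P_t(\mathcal X_*)=1$ by \eqref{tail} and \eqref{compact}. Let $d\mathbf P=dP_t\,dt$.

The quantities $\mu_N$, $\se_N$ and $\cT_N(X)$, $X\in\{X_0,X_1\}$, are bounded in mean square, by Lemma \ref{replace}, Lemma \ref{stress} and \eqref{tail}. By the Riesz representation theorem there are $\tilde\mu\in L^2(\mathbf P;L^2(\T^d))$ and $\tilde\se,\cT(X)\in L^2(\mathbf P)$ such that
\begin{gather*}
\langle\Phi\,\zeta\mu_N\rangle\to\int\Phi\Big(\int\zeta\tilde\mu\,dx\Big)d\mathbf P,\\
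\langle\Phi\,\se_N\rangle\to\int\Phi\,\tilde\se\,d\mathbf P,\qquad\langle\Phi\,\cT_N(X)\rangle\to\int\Phi\,\cT(X)\,d\mathbf P
\end{gather*}
for all cylinder functions $\Phi$ and smooth $\zeta(x,t)$. Set
\[
\mu=\frac{2m_\beta}\sigma\tilde\mu,\qquad\se=\frac{\tilde\se}\sigma .
\]
For smooth $X$ with $|X|\le1$, \eqref{compact} gives $\se_N\ge\sigma\int\chi_N\dv X-o(1)$ uniformly on regular configurations. We test this inequality and Lemma \ref{stress} with $\Phi\ge0$. It follows that, $\mathbf P$-a.e.,
\begin{equation}\label{lim1}
\se\ge|D\chi|(\T^d),\qquad\Big|\frac{\cT(X)}\sigma-\int\chi\dv(\xi\dv X)\Big|\le C\cE,\quad X\in\{X_0,X_1\}.
\end{equation}

\emph{Step 2: Fick's law and the dissipation.} Apply Lemma \ref{current} with $Y=X$. Since $\|\cosh^2v-1/M\|\to0$, \eqref{flux} and \eqref{one} give, for every cylinder field $Y$,
\begin{equation}\label{fick}
\langle Y\cdot j\rangle\to M\iint\tilde\mu\dv Y\,dx\,d\mathbf P .
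\end{equation}
By \eqref{alg} and \eqref{one}, we may replace $\eta_x\eta_y$ by $\sm_x\sm_y$, and hence by $m_\beta^2$, in the time integral of the expectation on the right of \eqref{flux}. For $Y$ vanishing after time $t$, the limit in \eqref{fick} is thus at most
\[
\Big(\liminf\int_0^t\cD_N\Big)^{1/2}\Big(M\iint|Y|^2\,dx\,d\mathbf P\Big)^{1/2}.
\]
By duality, $\tilde\mu\in L^2(\mathbf P;H^1)$ and
\begin{equation}\label{diss}
\sigma b\int_0^t\!\int\|\nabla\mu\|_{L^2}^2\,dP_\tau\,d\tau=M\int_0^t\!\int\|\nabla\tilde\mu\|_{L^2}^2\,dP_\tau\,d\tau\le\liminf\int_0^t\cD_N .
\end{equation}
Together with \eqref{EDI}, this gives, for a.e.\ $t$,
\begin{equation}\label{lim2}
\int\se\,dP_t+b\int_0^t\!\int\|\nabla\mu\|_{L^2}^2\,dP_\tau\,d\tau\le|\Sigma_0| .
\end{equation}
By \eqref{gen}, \eqref{flux} and \eqref{fick}, for cylinder functions independent of $t$,
\begin{equation}\label{liouville}
\frac d{dt}\int\Phi\,dP_t=-M\iint\nabla\tilde\mu\cdot\nabla\Phi'\,dx\,dP_t .
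\end{equation}

\emph{Step 3: the Gibbs--Thomson law.} For $X\in\{X_0,X_1\}$ let
\[
\Pi(X)=\av\dv X\int_0^1\tanh(h+\tau\lambda)\,d\tau .
\]
This function is slow, and $\Pi(X)-\int\varphi_N\dv X\to0$ uniformly on regular configurations. Since $a\nabla\sm=(\eta-\tanh v)\nabla h$, integration by parts in the $\eps$-smooth term $X\cdot\nabla\ln\cosh v$ yields
\begin{equation}\label{microGT}
\frac1\eps\av a\,X\cdot\nabla\sm=-\cT_N(X)+\frac\lambda\eps\Pi(X)+o(1).
\end{equation}
Let $X'\in\{X_0,X_1\}$ as well, and let $\Phi$ be a cylinder function. Apply Lemma \ref{current} with $Y=\sm X$ and the slow function $\Phi\,\Pi(X')$.

By \eqref{compact} and the compactness of $\mathcal X_*$, the $n$-th Fourier partial sum of $\varphi_N$ approximates $\sm$ in $L^2$, uniformly on regular configurations, as $N\to\infty$ and then $n\to\infty$. So the field $A$ of Lemma \ref{current} is approximated in $\|\cdot\|$ by cylinder fields. From \eqref{flux} and \eqref{fick} we get
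\[
\eps^{-1}\langle\Phi\,\Pi(X')\,a\dv(\sm X)\rangle\to-\int\Phi\Big(\int\varphi\dv X'\Big)\Big(\int\varphi\,X\cdot\nabla\tilde\mu\Big)d\mathbf P .
\]
Similarly, \eqref{one} gives
\[
\eps^{-1}\langle\Phi\,\Pi(X')\,a\,\sm\dv X\rangle\to\int\Phi\Big(\int\varphi\dv X'\Big)\Big(\int\varphi\,\tilde\mu\dv X\Big)d\mathbf P .
\]
Subtracting and using \eqref{microGT}, we find
\[
\Big\langle\Phi\,\Pi(X')\Big(\cT_N(X)-\frac\lambda\eps\Pi(X)\Big)\Big\rangle\to\int\Phi\Big(\int\varphi\dv X'\Big)\Big(\int\varphi\dv(\tilde\mu X)\Big)d\mathbf P .
\]
Now subtract the same relation with $X$ and $X'$ interchanged. The terms containing $\lambda/\eps$ cancel exactly. With $\mathcal R(X)=\cT(X)/\sigma-\int\chi\dv(\mu X)$, the result is
\[
\mathcal R(X_0)\int\chi\dv X_1=\mathcal R(X_1)\int\chi\dv X_0\qquad\mathbf P\text{-a.e.}
\]
Whenever $\int\chi\dv X_1\ne0$, we can therefore add a constant to $\mu$ so that $\mathcal R(X_0)=\mathcal R(X_1)=0$. By \eqref{lim1}, hypothesis \eqref{GT} then holds.

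\medskip
\emph{Step 4: identification of the limit.} Embed $\mathcal X$ in $\R^{\mathbb N}$ by means of Fourier coefficients. By \eqref{liouville} and Lemma \ref{super}, there is a random weakly continuous path $\varphi(t)$ with marginals $P_t$ that solves $\partial_t\varphi=M\Delta\tilde\mu(t,\varphi)$. In other words, $\partial_t\chi=b\Delta\mu$. Almost surely the path lies in $\mathcal X_*$ at all rational times, hence at all times, and so it is continuous in $L^1$.

By Steps 1--3, almost every path satisfies the hypotheses of Proposition \ref{stab}. We integrate the second inequality in \eqref{stab1}, take expectations and add \eqref{lim2}. Since $\Xi(0)=|\Sigma_0|$, this gives
\[
\int\mathcal M\,dP_t\le C\int_0^t\!\int\mathcal M\,dP_\tau\,d\tau\qquad\text{for a.e. }t .
\]
Gronwall's lemma and the first inequality in \eqref{stab1} show that $P_t=\delta_{\bar\varphi(t)}$ for a.e.\ $t$. By continuity this holds for all $t$. Thus $\varphi_N(t)\to\bar\varphi(t)$ in probability for every $t$.

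\medskip
\emph{Step 5: uniformity in time.} We may take $\zeta$ smooth. Let $U=\av\eta\zeta$, which changes by $O(N^{-d-1})$ at each jump, and write $U_t=U(\eta(t))$. The stationary process is reversible. Take the exponential martingale of $\alpha'\Lambda U$ forward in time and that of $-\alpha'\Lambda U$ backward in time. The Cauchy--Schwarz inequality gives, for fixed $\alpha'\in\R$ and large $N$,
\begin{align*}
\E_\pi e^{\alpha'\Lambda(U_t-U_{t'})}&\le\exp\Big(|t-t'|\,\frac{N^2}\eps\sup_\eta\sum_{\{x,y\}}\psi_{xy}c_{xy}\big[\cosh\big(\alpha'\Lambda(U(\eta^{xy})-U(\eta))\big)-1\big]\Big)\\
&\le e^{C\alpha'^2\Lambda|t-t'|}.
\end{align*}
Since $f_0\le e^{E_*\Lambda}$, the choice $\alpha'=\pm(E_*+2)/\delta$ shows that $\PP(|U_t-U_{t'}|>\delta)\le2e^{-\Lambda}$ whenever $|t-t'|\le c\,\delta^2$. We take a union bound over a time grid of mesh $N^{-2d-7}$. The total jump rate is $O(N^{d+3})$, so with probability tending to one each grid interval contains at most one jump. Thus $U_t$ is asymptotically equicontinuous in probability. With Step 4, this proves the first assertion of the theorem.

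\medskip
\emph{Step 6: convergence of the entropy.} Step 4 gives $\nabla\mu=\nabla\bar\mu$, and \eqref{MS} gives $\frac d{dt}|\Sigma_t|=-b\|\nabla\bar\mu\|_{L^2}^2$. So \eqref{EDI} and \eqref{diss} imply $\limsup\Lambda^{-1}\Ent(f_t)\le\sigma|\Sigma_t|$ for the conditioned initial law. By \eqref{L1conv}, the discarded part of the initial law carries entropy $o(\Lambda)$. Since the entropy is convex and nonincreasing in time, the bound extends to the original law. The reverse inequality follows from $\Ent(f_t)\ge\Lambda\E\se_N(t)-o(\Lambda)$, Step 4 and \eqref{compact}. \hfill$\square$

\appendix
\section{Useful tools}

The first result is the compactness and lower bound theorem of Alberti and Bellettini \cite{AB2}, applied in small balls. It is combined with their theorem \cite{AB1} that the surface tension is given by a one-dimensional problem.

\begin{lemma}\label{AB}
Let $k\in C_c(\R^d)$ be even and nonnegative, with $k(0)>0$. Let $\eps\to0$ and $u_\eps:\T^d\to[-1,1]$, and suppose that
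\[
\frac1{4\eps}\int k(z)|u_\eps(x+\eps z)-u_\eps(x)|^2\,dz+\frac1\eps F(u_\eps(x))
\]
converges weakly-$*$ to a finite measure $\mathfrak e$. Then a subsequence of $u_\eps$ converges in $L^1$ to $m_\beta(2\chi-1)$, with $\chi\in BV(\T^d;\{0,1\})$, and $\mathfrak e\ge\sigma_k(\nu)|D\chi|$. Here $\sigma_k(\nu)$ is the infimum \eqref{sigma} with $\bar J(r)$ replaced by $\int_{\{z\cdot\nu=r\}}k$.
\end{lemma}

The second is the moving particle lemma of Quastel and Yau; see \cite{Qu}. We recall its short proof.

\begin{lemma}\label{moving}
Let $\pi_0$ be a product measure on $\{\pm1\}^{\{0,\dots,n\}}$ with means in $[-m,m]$, where $m<1$. For a function $U$, let $\Delta_{ij}=\|U(\eta^{ij})-U(\eta)\|_{L^2(\pi_0)}$. Then $\Delta_{0n}^2\le C_m\,n\sum_{i<n}\Delta_{i,i+1}^2$.
\end{lemma}

\begin{proof}
The inequality is linear in $\pi_0$, so we may assume that all means equal $\pm m$. Let $i_0,\dots,i_k$ be sites such that the interior ones have equal means. Any permutation of these sites changes $\pi_0$ by a bounded factor. Writing the transposition $(i_0\,i_k)$ as a product of $2k-1$ transpositions $(i_j\,i_{j+1})$ gives $\Delta_{i_0i_k}\le C_m\sum_j\Delta_{i_ji_{j+1}}$. Apply this to the chain formed by $0$, the interior sites of mean $m$, and $n$, and then to each gap of that chain. The Cauchy--Schwarz inequality concludes the proof.
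\end{proof}

The third is the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}.

\begin{lemma}\label{super}
Let $(P_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$, and let $c^i(t,z)$ be Borel functions in $L^1(dP_t\,dt)$. Suppose that $\frac d{dt}\int\Phi\,dP_t=\int\sum_ic^i\partial_i\Phi\,dP_t$ for all smooth functions $\Phi$ of finitely many coordinates that are bounded together with their gradients. Then there is a probability measure on $C([0,T];\R^{\mathbb N})$ with marginals $P_t$, concentrated on paths whose coordinates are absolutely continuous and satisfy $\dot z^i=c^i(t,z)$ for a.e.\ $t$.
\end{lemma}

\begin{thebibliography}{99}
\small
\bibitem{AB1} G. Alberti and G. Bellettini, A nonlocal anisotropic model for phase transitions. Part I: the optimal profile problem, Math. Ann. 310 (1998), 527--560.
\bibitem{AB2} G. Alberti and G. Bellettini, A non-local anisotropic model for phase transitions: asymptotic behaviour of rescaled energies, European J. Appl. Math. 9 (1998), 261--284.
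\bibitem{ABCP} G. Alberti, G. Bellettini, M. Cassandro and E. Presutti, Surface tension in Ising systems with Kac potentials, J. Stat. Phys. 82 (1996), 743--796.
\bibitem{ABC} N. D. Alikakos, P. W. Bates and X. Chen, Convergence of the Cahn--Hilliard equation to the Hele-Shaw model, Arch. Rational Mech. Anal. 128 (1994), 165--205.
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, Functions of Bounded Variation and Free Discontinuity Problems, Oxford University Press, 2000.
\bibitem{AT} L. Ambrosio and D. Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, Anal. PDE 7 (2014), 1179--1234.
\bibitem{CD} S. Chatterjee and A. Dembo, Nonlinear large deviations, Adv. Math. 299 (2016), 396--450.
\bibitem{Chen} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation, J. Differential Geom. 44 (1996), 262--311.
\bibitem{DOPT} A. De Masi, E. Orlandi, E. Presutti and L. Triolo, Glauber evolution with Kac potentials I. Mesoscopic and macroscopic limits, interface dynamics, Nonlinearity 7 (1994), 633--696.
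\bibitem{ES} J. Escher and G. Simonett, Classical solutions for Hele-Shaw models with surface tension, Adv. Differential Equations 2 (1997), 619--642.
\bibitem{FS} M. Fathi and M. Simon, The gradient flow approach to hydrodynamic limits for the simple exclusion process, in: From Particle Systems to Partial Differential Equations III, Springer, 2016.
\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux and T. M. Simon, A weak-strong uniqueness principle for the Mullins--Sekerka equation, arXiv:2404.02682.
\bibitem{GGG} C. G. Gal, A. Giorgini and M. Grasselli, The nonlocal Cahn--Hilliard equation with singular potential: well-posedness, regularity and strict separation property, J. Differential Equations 263 (2017), 5253--5297.
\bibitem{GG} C. G. Gal and M. Grasselli, Longtime behavior of nonlocal Cahn--Hilliard equations, Discrete Contin. Dyn. Syst. 34 (2014), 145--179.
\bibitem{GL1} G. Giacomin and J. L. Lebowitz, Phase segregation dynamics in particle systems with long range interactions I. Macroscopic limits, J. Stat. Phys. 87 (1997), 37--61.
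\bibitem{GL2} G. Giacomin and J. L. Lebowitz, Phase segregation dynamics in particle systems with long range interactions II. Interface motion, SIAM J. Appl. Math. 58 (1998), 1707--1729.
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, Comm. Math. Phys. 118 (1988), 31--59.
\bibitem{HS} S. Hensel and K. Stinson, Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow, Arch. Ration. Mech. Anal. 248 (2024), Paper No. 8.
\bibitem{KS} M. A. Katsoulakis and P. E. Souganidis, Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics, Comm. Math. Phys. 169 (1995), 61--97.
\bibitem{Le} N. Q. Le, A Gamma-convergence approach to the Cahn--Hilliard equation, Calc. Var. Partial Differential Equations 32 (2008), 499--522.
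\bibitem{LW} M. Lv and H. Wu, Long-time behavior of a nonlocal Cahn--Hilliard equation with nonlocal dynamic boundary condition and singular potentials, arXiv:2509.10304.
\bibitem{Or} E. Orlandi, Spectral properties of integral operators in problems of interface dynamics, arXiv:1411.6896.
\bibitem{Po} A. Poiatti, The 3D strict separation property for the nonlocal Cahn--Hilliard equation with singular potential, Anal. PDE 18 (2025), 109--139.
\bibitem{Qu} J. Quastel, Bulk diffusion in a system with site disorder, Ann. Probab. 34 (2006), 1990--2036.
\bibitem{SS} E. Sandier and S. Serfaty, Gamma-convergence of gradient flows with applications to Ginzburg--Landau, Comm. Pure Appl. Math. 57 (2004), 1627--1672.
\bibitem{Sp} H. Spohn, Interface motion in models with stochastic dynamics, J. Stat. Phys. 71 (1993), 1081--1132.
\end{thebibliography}

\end{document}
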